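\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathsf{B}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Binormal Flow of Rectifiable Curves]{The Periodic Focusing NLS Equation and the Binormal Flow of Rectifiable Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The focusing nonlinear Schr\"odinger (NLS) equation with periodic initial data is equivalent to the motion of a closed or screw-periodic space curve by its binormal curvature. We show that this motion extends uniquely to a global, continuous, length-preserving flow on all such rectifiable curves that do not retrace themselves, provided that curves are considered up to a shift of arclength. The tangent vector need only be measurable, which for NLS is half a derivative below the scaling-critical regularity. The solution is the limit of iterates of a Darboux transformation, and each iterate is computed from a linear Volterra integral equation. As an application, we prove that a regular polygon evolves at rational times into skew polygons with the number of sides and the angles predicted by de la Hoz and Vega.
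\end{abstract}

\maketitle

\section{Introduction}
The focusing NLS equation
\begin{equation}\label{NLS}
iq_t+q_{xx}+2|q|^2q=0
\end{equation}
can be read in two ways: as an equation for a wave envelope, and, following Hasimoto \cite{H1972}, as the binormal flow (or vortex filament equation)
\begin{equation}\label{BF}
\gamma_t=\gamma_x\times\gamma_{xx},\qquad |\gamma_x|=1,
\end{equation}
for a curve in $\R^3$ of curvature $2|q|$. A periodic $q$ corresponds to a curve that is invariant under a screw motion. Conversely, every smooth curve of this kind, and in particular every smooth closed curve, arises from a periodic $q$ after a Galilean transformation. The tangent vector $S=\gamma_x$ solves the Schr\"odinger map equation $S_t=S\times S_{xx}$.

For regular data the periodic problem is well understood. It is globally well-posed for $q\in L^2$ \cite{B1993}, and finite-gap data lead to theta functions \cite{BBEIM1994}. For general smooth data, Deconinck, Fokas, and Lenells \cite{DFL2021,FL2021} expressed the solution, under an assumption on the poles of a spectral function, through a Riemann--Hilbert problem built from the initial datum alone. Below $L^2$, the scaling-critical space is $H^{-1/2}$. On the line, well-posedness holds in $H^s$ exactly for $s>-1/2$ \cite{HKV2024}. On the circle, a solution for white-noise data, which lie just below the critical regularity, was obtained recently \cite{WN2026}.

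The natural data for \eqref{BF} are rougher. A regular polygon corresponds to a Dirac comb, which is critical, and a general rectifiable curve has the regularity of $q\in H^{-1}$. Jerrard and Smets \cite{JS2012,JS2015} introduced a weak form of \eqref{BF} for such curves. They constructed generalized (varifold) solutions, and proved uniqueness and stability as long as one of the solutions being compared is smooth. De la Hoz and Vega \cite{HV2014} deduced, assuming uniqueness, that a regular polygon becomes a skew polygon at every rational time. Banica and Vega \cite{BV2020} constructed evolutions of infinite polygonal lines whose angles decay at infinity. These works leave two questions open:
\begin{enumerate}
\item[$-$] Does a closed rectifiable curve have a well-defined evolution? That is, do the solutions issuing from its smooth approximations converge, to a limit that is independent of the approximation and loses no length?
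\item[$-$] Can this evolution be computed from the initial datum by linear operations, as in the smooth case, and does it agree with the prediction of \cite{HV2014}?
\end{enumerate}

We answer both questions affirmatively for all curves that do not retrace themselves. This class contains every rectifiable Jordan curve. The restriction cannot be dropped, and the solution must be considered up to a shift of $x$ (Remark \ref{sharp}).

The proof has three ingredients. First, the difference between the length and the normalized Lyapunov exponent of the Lax operator is a conserved quantity, which we call the defect. Using entire functions and real trees, we show that it becomes small at high frequency exactly when the curve does not retrace itself. Hyperbolic developments and trees were used to study signatures of paths in \cite{HL2010,BGLY2016}. Second, we compare the flow with a simpler evolution that commutes with it. This is the strategy of Killip and Vi\c san \cite{KV2019}, but in place of their Hamiltonian flows we iterate a Darboux transformation, which involves only a unit vector field. The use of such transformations as a time step goes back to \cite{Ho2008,PSW2007}; see also \cite{BLPT2020}. Third, we measure the position of the curve by line integrals in which the logarithm of a Floquet solution replaces arclength. An integration by parts, modeled on the weak formulation of \cite{JS2015}, then removes every derivative of $S$. The resulting comparison estimate involves the defect and no norm of the curvature.

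The main result is stated and proved in Section \ref{mainsec}. Regular polygons are treated in Section \ref{polysec}.

\section{The Main Result}\label{mainsec}
Let $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices, and put $\hat v=v\cdot\sigma$, so that $\hat v\hat w=(v\cdot w)I+i\,\widehat{v\times w}$. Let $G$ be a proper rigid motion of $\R^3$ with rotation part $R$, and choose $g\in SU(2)$ with $\widehat{Rv}=g\hat vg^{-1}$. We denote by $\mathcal C_G$ the set of Lipschitz maps $\gamma:\R\to\R^3$ such that
\[
\gamma(x+1)=G\gamma(x),\qquad |S|=1\ \text{a.e.},\quad\text{where } S=\gamma_x .
\]
Closed curves of length one correspond to $G=\mathrm{id}$; other lengths follow by scaling. Smooth data in $\mathcal C_G$ have unique global smooth solutions of \eqref{BF} in $\mathcal C_G$, by \cite{H1972,B1993}. We put
\[
\dist(\gamma,\tilde\gamma)=\inf_{c\in\R}\,\sup_{x\in\R}|\gamma(x+c)-\tilde\gamma(x)|
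\]
and identify curves at distance zero. Such curves differ by a shift of $x$ and a limit of powers of $G$. Since all curves have unit speed, uniform convergence in $\mathcal C_G$ implies convergence of $S$ in $L^2(0,1)$.

Following \cite{HL2010}, an arc $\gamma|_{[a,b]}$ with $a<b$ is \emph{tree-like} if there is a continuous $h\ge0$ with $h(a)=h(b)=0$ and
\begin{equation}\label{height}
|\gamma(y)-\gamma(x)|\le h(x)+h(y)-2\min_{[x,y]}h,\qquad a\le x\le y\le b .
\end{equation}
We call $\gamma$ \emph{reduced} if it has no tree-like arc, and write $\mathcal X_G$ for the set of reduced curves in $\mathcal C_G$. Every locally injective curve in $\mathcal C_G$ is reduced. Indeed, $h$ cannot be constant on an interval, so the components of its superlevel sets around a maximum point give arbitrarily short closed arcs.

Define $\Phi$ by the linear Volterra equation
\begin{equation}\label{volterra}
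\Phi(x,k)=I-ik\int_0^x\hat S(y)\Phi(y,k)\,dy,\qquad k\in\C,
\end{equation}
and let $M(k)=g^{-1}\Phi(1,k)$. If $\gamma$ is the curve associated with a periodic $q$, then $\tr M$ is the discriminant $\Delta$ of \cite{DFL2021}, up to the sign of $k$. For $\im k>0$, define the Lyapunov exponent and the \emph{defect} by
\[
\ell(k)=\log\big(\text{spectral radius of }M(k)\big),\qquad \delta(k)=1-\frac{\ell(k)}{\im k}.
\]
If $\ell(k)>0$, a \emph{Floquet solution} at $k$ is a function $\psi(x)=\Phi(x,k)\psi(0)$, where $\psi(0)$ is an eigenvector of $M(k)$ for the eigenvalue of larger modulus. For nonzero $\psi\in\C^2$, let $[\psi]=\psi^*\sigma\psi/|\psi|^2$; this is a unit vector in $\R^3$. For $\epsilon>0$ with $\delta(k_\epsilon)<1$, we set
\begin{equation}\label{Ddef}
D_\epsilon\gamma=\gamma-\epsilon[\psi],\qquad \psi\ \text{a Floquet solution at}\ k_\epsilon=\frac{1+i}{2\epsilon}.
\end{equation}

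\begin{theorem}\label{mainth}
For every $G$, the smooth curves are dense in $\mathcal X_G$, and the flow \eqref{BF} extends uniquely to a continuous flow
\[
\R\times\mathcal X_G\to\mathcal X_G,\qquad (t,\gamma)\mapsto\B_t\gamma .
\]
It has the following properties.
\begin{enumerate}
\item[(a)] The function $\tr M(k)$ is conserved.
\item[(b)] For every $\gamma\in\mathcal X_G$ there are $\epsilon_j\to0$ with $\delta(k_{\epsilon_j})\to0$. Along any such sequence,
\[
\B_t\gamma=\lim_{j\to\infty}D_{\epsilon_j}^{\lfloor 2t/\epsilon_j^2\rfloor}\gamma,
\]
uniformly for $t$ in compact subsets of $[0,\infty)$.
\item[(c)] If $G_m\to G$ and $\gamma_m\in\mathcal X_{G_m}$ converges locally uniformly to $\gamma\in\mathcal X_G$, then for each $t$ suitable shifts of $\B_t\gamma_m$ converge locally uniformly to $\B_t\gamma$.
\item[(d)] For closed curves, $\B_t\gamma$ is a weak solution in the sense of \cite{JS2015}: for every smooth vector field $X$ on $\R^3$,
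\begin{equation}\label{weak}
\frac{d}{dt}\int_0^1X(\gamma)\cdot S\,dx=-\int_0^1 S\cdot\big(S\cdot\nabla\big)(\curl X)(\gamma)\,dx .
\end{equation}
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section.

\subsection*{The Lax pair}
Equation \eqref{BF} implies the compatibility of the system \cite{ZT1979}
\begin{equation}\label{lax}
\psi_x=-ik\hat S\psi,\qquad \psi_t=V\psi,\qquad V=-ik\hat\gamma_t+2ik^2\hat S .
\end{equation}
We shall use the following elementary rule repeatedly. If $\psi'=(\hat u+i\hat v)\psi$ with $u,v\in\R^3$, and $N=[\psi]$, then
\begin{equation}\label{rule}
(\log|\psi|)'=u\cdot N,\qquad N'=2\big(u-(u\cdot N)N\big)-2v\times N .
\end{equation}

The definitions of $\Phi,M,\ell,\delta$ make sense also when $|S|\le1$. The matrix $E(y,x)=\Phi(y,k)\Phi(x,k)^{-1}$ is entire in $k$, has determinant one, and is unitary for real $k$. By \eqref{rule},
\begin{equation}\label{Ebound}
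\|E(y,x)\|\le\exp\Big(|\im k|\int_x^y|S|\Big),\qquad x\le y .
\end{equation}
In particular, $0\le\delta\le1$. Since $\Phi(x+1)=g\Phi(x)M$, a shift of $x$ conjugates $M$, and $\Phi(n)=g^nM^n$. By the Arzel\`a--Ascoli theorem and uniqueness for \eqref{volterra}, $\Phi$ depends continuously on $\gamma$ under locally uniform convergence of $1$-Lipschitz curves. Hence $\delta(k)$ is continuous in $(\gamma,G)$. So is a Floquet solution, up to a scalar factor, because its eigenvalue is simple.

Let $\gamma\in\mathcal C_G$, let $\psi$ be a Floquet solution at $k$, and put $b=\log|\psi|$ and $N=[\psi]$. Then $b(x+1)=b(x)+\ell(k)$ and $N(x+1)=RN(x)$. By \eqref{rule},
\begin{equation}\label{floquet}
b_x=(\im k)\,S\cdot N,\qquad |N_x|=2|k||S\times N|,\qquad \int_0^1|S-N|^2dx=2\delta(k).
\end{equation}
For a smooth solution of \eqref{BF} we have $V(x+1)=gV(x)g^{-1}$. Therefore $\tr M$ and $\delta$ are conserved, and a Floquet solution at $t=0$ extends to a solution of both equations \eqref{lax} that is a Floquet solution at every time.

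\subsection*{The defect of a reduced curve}
\begin{lemma}\label{defectlemma}
Let $\gamma$ be $1$-Lipschitz with $\gamma(x+1)=G\gamma(x)$. Then $\liminf_{\epsilon\to0}\delta(k_\epsilon)=0$ if and only if $\gamma\in\mathcal X_G$.
\end{lemma}

\begin{proof}
Suppose that the limit inferior is zero. Then $|S|=1$ a.e.\ by \eqref{Ebound}. If $\gamma|_{[a,b]}$ were tree-like, all its iterated integrals would vanish \cite{HL2010}, so that $E(b,a)=I$. For an integer $n\ge b-a$, the matrix $M^n$ is conjugate to $g^{-n}E(a+n,a)=g^{-n}E(a+n,b)$. Then \eqref{Ebound} gives $\delta(k)\ge(b-a)/n$ for all $k$, a contradiction.

For the converse, let $d(x,y)$ be the exponential type of $k\mapsto E(y,x)$. We use two classical facts about an entire function $f\not\equiv0$ of exponential type that is bounded on $\R$ \cite[Chapters 7 and 11]{Boas}. The first is Bernstein's inequality: $|f'(0)|$ is at most the type of $f$ times $\sup_\R|f|$. The second is that, for a constant $c_f$,
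\[
\limsup_{r\to\infty}r^{-1}\log|f(re^{i\theta})|=c_f\sin\theta,\qquad 0<\theta<\pi,
\]
and that the limit exists for almost every $\theta$. The norm of $E$ is the same at $k$ and $\bar k$. Hence the second fact holds for $\|E(y,x)\|$ with the constant $d(x,y)$. Since $\partial_kE(y,x)=-i(\hat\gamma(y)-\hat\gamma(x))$ at $k=0$, the first fact and \eqref{Ebound} give
\begin{equation}\label{sandwich}
|\gamma(y)-\gamma(x)|\le d(x,y)\le|y-x| .
\end{equation}

The number $2\log\|E(y,x)\|$ is the distance between the images of $\Phi(x)^{-1}$ and $\Phi(y)^{-1}$ in the hyperbolic space $SL_2(\C)/SU(2)$. That space satisfies the four-point inequality up to an additive constant. Given $x_1,\dots,x_4$, choose a ray on which the limits exist for all pairs, divide by $|k|$, and let $k\to\infty$. We find that $d$ is a pseudometric with
\[
d(x_1,x_2)+d(x_3,x_4)\le\max\{d(x_1,x_3)+d(x_2,x_4),\ d(x_1,x_4)+d(x_2,x_3)\}.
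\]
Such a space maps isometrically into a real tree \cite[Chapter 2]{C2001}. Let $\iota$ be the resulting map from $\R$ to the tree; it is continuous by \eqref{sandwich}.

Suppose that $\iota(a)=\iota(b)$ with $a<b$, and put $h(x)=d(a,x)$. For $a\le x\le y\le b$, the median of $\iota(a),\iota(x),\iota(y)$ lies on the segment from $\iota(x)$ to $\iota(y)$, hence in $\iota([x,y])$. Its distance from $\iota(a)$ is $\frac12(h(x)+h(y)-d(x,y))$, so this number is at least $\min_{[x,y]}h$. By \eqref{sandwich}, condition \eqref{height} holds. Thus
\begin{equation}\label{treelike}
d(a,b)=0\quad\Longrightarrow\quad\gamma|_{[a,b]}\ \text{is tree-like}.
\end{equation}

If $\gamma\in\mathcal X_G$, it follows that $\iota$ is injective. An injective path in a real tree runs monotonically along a segment, so $d$ is additive over partitions of $[0,2]$. By \eqref{sandwich}, $d(0,2)$ equals the length of $\gamma|_{[0,2]}$, which is $2$. Finally, $M^2=(\tr M)M-I$ and $\|M^2\|=\|\Phi(2)\|$ give
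\[
2e^{\ell(k)}\ge|\tr M(k)|\ge e^{-\im k}\big(\|\Phi(2,k)\|-1\big).
\]
Hence $\limsup\ell(k)/\im k=1$ along the ray $\arg k=\pi/4$.
\end{proof}

\subsection*{The Darboux transformation}
Fix $\epsilon$ and write $D=D_\epsilon$. Let $\psi$ be as in \eqref{Ddef}, put $N=[\psi]$ and $P=\frac12(I+\hat N)$, and define
\[
\chi(k)=I-kW=\Big(1-\frac{k}{k_\epsilon}\Big)P+\Big(1-\frac{k}{\bar k_\epsilon}\Big)(I-P),\qquad W=\epsilon(I-i\hat N).
\]

\begin{lemma}\label{darbouxlemma}
On the set where $\delta(k_\epsilon)<1$, the map $D$ preserves $\mathcal C_G$ and $\tr M$, commutes with shifts, and is continuous in $(\gamma,G)$. If $\gamma(x,t)$ is a smooth solution of \eqref{BF}, then so is $D\gamma(x,t)$. For $k\neq k_\epsilon,\bar k_\epsilon$, multiplication by $\chi(k)$ maps solutions of \eqref{lax} for $\gamma$ to solutions for $D\gamma$, and Floquet solutions to Floquet solutions.
\end{lemma}

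\begin{proof}
Write $\tilde\gamma=D\gamma$ and $v^\perp=v-(v\cdot N)N$. Let $\mathcal Ov=(v\cdot N)N+N\times v$ be the rotation by $\pi/2$ about $N$, so that $\widehat{\mathcal Ov}=W\hat vW^{-1}$. By \eqref{rule},
\begin{equation}\label{Nx}
\epsilon N_x=S^\perp-N\times S,\qquad \tilde S=S-\epsilon N_x=\mathcal OS .
\end{equation}
Hence $\tilde\gamma\in\mathcal C_G$. The two expressions for $\tilde S$ are the coefficients of $k$ and $k^2$ in the identity $\chi_x-ik\chi\hat S=-ik\hat{\tilde S}\chi$. Since $\chi(x+1)=g\chi(x)g^{-1}$, it follows that $\tilde M$ is conjugate to $M$ for $k\ne k_\epsilon,\bar k_\epsilon$, and that $\chi$ maps Floquet solutions to Floquet solutions. The statements on shifts and continuity follow from the corresponding properties of $\psi$.

Now let $\gamma$ be a smooth solution, and let $\psi$ solve both equations \eqref{lax} at $k_\epsilon$. Then $\psi^\dagger=(-\bar\psi_2,\bar\psi_1)^T$ solves them at $\bar k_\epsilon$. Differentiating $\chi(k_\epsilon)\psi=0$ and $\chi(\bar k_\epsilon)\psi^\dagger=0$ in $t$, we see that $\tilde V=(\chi_t+\chi V)\chi^{-1}$ has no poles. It is therefore a quadratic polynomial in $k$, and its expansions at $0$ and $\infty$ give
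\[
\tilde V=-ik\hat{\tilde\gamma}_t+2ik^2\hat{\tilde S}.
\]
The coefficient of $k^2$ in the compatibility condition of $-ik\hat{\tilde S}$ and $\tilde V$ reads $\tilde S\times\tilde\gamma_t=-\tilde S_x$. It remains to check that $\tilde S\cdot\tilde\gamma_t=0$. Since $2ik_\epsilon^2=-\epsilon^{-2}$, the rule \eqref{rule} gives $\tilde\gamma_t=\mathcal O\gamma_t+2\epsilon^{-1}S^\perp$. Both terms are orthogonal to $\mathcal OS$.
\end{proof}

\subsection*{Comparison of the two evolutions}
Fix $k_0$ with $\eta_0=\im k_0>0$, and put $\tau=\epsilon^2/2$. For small $\epsilon$, the matrix $\chi(k_0)$ is a constant scalar multiple of $e^{\beta\hat N}$, where
\begin{equation}\label{beta}
\beta=\frac12\log\frac{1-k_0/k_\epsilon}{1-k_0/\bar k_\epsilon}=i\epsilon k_0+2i\tau k_0^2+O(\epsilon^3).
\end{equation}
From now on $\psi$ denotes a Floquet solution at $k_0$, while $N$ still denotes the vector in $D\gamma=\gamma-\epsilon N$. We extend $D$ to pairs by $D(\gamma,\psi)=(D\gamma,e^{\beta\hat N}\psi)$. The \emph{offset} of a pair is the number $c=-\log|\psi(0)|/\ell(k_0)$.

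\begin{lemma}\label{keylemma}
Let $0<w\le1/2$. There are $\epsilon_0>0$ and $C_0\ge1$, depending only on $k_0$ and $w$, with the following property. Let $\gamma$ be a smooth solution of \eqref{BF} in $\mathcal C_G$ with $\delta(k_0)\le w$, and let $\psi$ be a Floquet solution of both equations \eqref{lax} at $k_0$. Let $\epsilon\le\epsilon_0$ satisfy $\delta(k_\epsilon)<1$. Let $t\ge0$ and $n=\lfloor t/\tau\rfloor$. Denote by $c(t)$ the offset of $(\gamma,\psi)$ at time $t$, and by $c_n$ the offset of $D^n(\gamma,\psi)$ at time $0$. Then
\begin{equation}\label{key}
\sup_{y\in\R}\big|\gamma(y+c(t),t)-(D^n\gamma)(y+c_n,0)\big|\le Cw+C_0(1+t)\big(\sqrt{\delta(k_\epsilon)}+\epsilon\big),
\end{equation}
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
The constants in the $O$-terms below depend only on $k_0$ and $w$. Write $b=\log|\psi|$, $\nu=[\psi]$, and $\ell_0=\ell(k_0)\in[\eta_0/2,\eta_0]$.

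\emph{Step 1: an observable.} The function $1-S\cdot\nu$ is nonnegative and has mean $\delta(k_0)$. Hence \eqref{floquet} gives
\begin{equation}\label{blinear}
\big|b(x)/\ell_0-(x-c)\big|\le 2w,\qquad x\in\R .
\end{equation}
Fix a smooth $\phi_0\ge0$ supported in $[-1,1]$ with integral one. For $y\in\R$, put
\[
\phi(b)=\frac1{\ell_0w}\,\phi_0\Big(\frac{b/\ell_0-y}{w}\Big),\qquad F(\gamma,\psi)=\int_\R\gamma\,\phi(b)\,b_x\,dx .
\]
The weight $\phi(b)b_x$ has integral one, is bounded by $C/w$, and is supported in $|x-y-c|\le3w$. Therefore
\begin{equation}\label{Fapprox}
|F(\gamma,\psi)-\gamma(y+c)|\le Cw .
\end{equation}
If $\gamma$ and $b$ depend smoothly on a parameter $s$, an integration by parts gives
\begin{equation}\label{variation}
\partial_sF=\int_\R\phi(b)\,(\gamma_sb_x-\gamma_xb_s)\,dx .
\end{equation}

\emph{Step 2: its change under the flow.} By \eqref{rule}, $b_t=\eta_0\gamma_t\cdot\nu+\omega S\cdot\nu$, where $\omega=\re(2ik_0^2)$. Since $\gamma_t\times S=S_x$, we have
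\[
\gamma_tb_x-Sb_t=\eta_0\,\nu\times S_x-\omega(S\cdot\nu)S .
\]
Another integration by parts gives $\partial_tF=H$, where
\begin{equation}\label{Hdef}
H(\gamma,\psi)=-\int_\R\Big(\eta_0\,(\phi(b)\nu)_x\times S+\omega\,\phi(b)(S\cdot\nu)S\Big)dx .
\end{equation}
By \eqref{floquet}, $(\phi(b)\nu)_x=O(1)$. Hence $H=O(1)$.

\emph{Step 3: its change under $D$.} For $0\le s\le1$, put
\[
\gamma^s=\gamma-s\epsilon N,\qquad\psi^s=e^{s\beta\hat N}\psi,\qquad b^s=\log|\psi^s|,\qquad\nu^s=[\psi^s].
\]
Let $\rho=|S-N|$. Then $\epsilon N_x=O(\rho)$ by \eqref{Nx}, while $b^s=b+O(\epsilon)$ and $\nu^s=\nu+O(\epsilon)$. Using $\partial_xe^{s\beta\hat N}=\sinh(s\beta)\hat N_x$ and \eqref{beta}, we find
\begin{align*}
(\partial_xe^{s\beta\hat N})e^{-s\beta\hat N}&=is\epsilon k_0\hat N_x+O(\epsilon\rho),\\
e^{s\beta\hat N}\hat Se^{-s\beta\hat N}&=\hat S+O(\epsilon\rho).
\end{align*}
Thus $\psi^s_x=(-ik_0\hat\gamma^s_x+O(\epsilon\rho))\psi^s$, and so
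\[
\partial_xb^s=\eta_0\,\gamma^s_x\cdot\nu^s+O(\epsilon\rho),\qquad
\partial_sb^s=\big(-\epsilon\eta_0+\tau\omega+O(\epsilon^3)\big)N\cdot\nu^s .
\]
It follows that
\[
\partial_s\gamma^s\,\partial_xb^s-\partial_x\gamma^s\,\partial_sb^s
=-\epsilon\eta_0\,\nu^s\times(N\times\gamma^s_x)-\tau\omega(S\cdot\nu)S+O(\epsilon^2\rho+\epsilon^3).
\]
We insert this in \eqref{variation}. Since $N\times\gamma_x^s=O(\rho)$, we may replace $\phi(b^s)$ and $\nu^s$ by $\phi(b)$ and $\nu$ at the cost of an error of the same size. By \eqref{Nx},
\[
\int_0^1N\times\gamma^s_x\,ds=\tfrac12N\times(S+\mathcal OS)=\tfrac12(N\times S-S^\perp)=-\tfrac\epsilon2N_x .
\]
The $x$-integration is over an interval of length $O(1)$, and $\int_0^1\rho\,dx\le\sqrt{2\delta(k_\epsilon)}$ by \eqref{floquet}. With $\mu=\sqrt{\delta(k_\epsilon)}+\epsilon$, we obtain
\[
F(D(\gamma,\psi))-F(\gamma,\psi)=\tau\int_\R\phi(b)\big(\eta_0\,\nu\times N_x-\omega(S\cdot\nu)S\big)dx+O(\tau\mu).
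\]
Integrating the first term by parts and then replacing $N$ by $S$, we arrive at
\begin{equation}\label{onestep}
F(D(\gamma,\psi))-F(\gamma,\psi)=\tau H(\gamma,\psi)+O(\tau\mu).
\end{equation}

\emph{Step 4: summation.} By Lemma \ref{darbouxlemma}, each $D^j(\gamma,\psi)$ consists of a smooth solution of \eqref{BF}, with the same defect as $\gamma$, and a Floquet solution of both its Lax equations. Let $f_j(t)$ be the value of $F$ on this pair at time $t$. Steps 2 and 3 give, uniformly in $j$ and $t$,
\[
f_j'=O(1),\qquad f_{j+1}=f_j+\tau f_j'+O(\tau\mu).
\]
The averages $\bar f_j(t)=\epsilon^{-1}\int_t^{t+\epsilon}f_j$ satisfy the same relations, and also $\bar f_j''=O(1/\epsilon)$. Since $\tau^2/\epsilon\le\tau\mu$, Taylor's formula gives
\[
\bar f_{j+1}(t)=\bar f_j(t+\tau)+O(\tau\mu).
\]
Hence $\bar f_n(0)=\bar f_0(n\tau)+O(n\tau\mu)$. Because $\bar f_j-f_j=O(\epsilon)$, we conclude that $f_n(0)=f_0(t)+O((1+t)\mu)$. Together with \eqref{Fapprox}, this proves \eqref{key}.
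\end{proof}

\subsection*{Passage to the limit}
We first check that smooth curves are dense in $\mathcal C_G$; they are locally injective and hence reduced. If $S$ is constant, there is nothing to prove. Otherwise, convolution with a narrow Gaussian gives a nearby smooth curve with the same periodicity and with length less than one per period. A small perturbation makes it an immersion. Inserting a small coil in each period raises its length to exactly one. By lower semicontinuity of length, the arclength parameter of this curve tends uniformly to $x$ as the approximation improves. Reparametrizing by arclength gives the desired approximation.

Now let $\gamma\in\mathcal X_G$, $T>0$, and $0<w\le1/2$. By Lemma \ref{defectlemma}, we can choose first $k_0$ and then $\epsilon\le\epsilon_0$ so that
\begin{equation}\label{choice}
\delta(k_0)<w,\qquad C_0(1+T)\big(\sqrt{\delta(k_\epsilon)}+\epsilon\big)<w .
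\end{equation}
These inequalities persist for all curves $\tilde\gamma$ near $\gamma$. If $\tilde\gamma$ is smooth, Lemma \ref{keylemma} gives
\begin{equation}\label{approx}
\dist\big(\B_t\tilde\gamma,\ D_\epsilon^{\lfloor t/\tau\rfloor}\tilde\gamma\big)\le(C+1)w,\qquad 0\le t\le T .
\end{equation}
Only finitely many powers of $D_\epsilon$ occur here, and each is continuous at $\gamma$. Since $w$ is arbitrary, $\B_t\tilde\gamma$ is Cauchy as the smooth curve $\tilde\gamma$ tends to $\gamma$, uniformly for $t\in[0,T]$.

The $1$-Lipschitz curves with $\gamma(x+1)=G\gamma(x)$ form a complete space under $\dist$. We define $\B_t\gamma$ as the limit in this space. It has the same function $\tr M$ as $\gamma$, which is (a). By Lemma \ref{defectlemma}, it therefore belongs to $\mathcal X_G$; in particular, no length is lost. Negative times are treated by the symmetry $\gamma(x,t)\mapsto\gamma(-x,-t)$.

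The convergence is locally uniform in $t$ and holds along every smooth approximating sequence. Hence $(t,\gamma)\mapsto\B_t\gamma$ is continuous. Uniqueness of the extension and the group law follow by density.

By density again, \eqref{approx} holds for every reduced curve that satisfies \eqref{choice}, whatever its rigid motion. This proves (b). It also proves (c), because $\delta$ and the powers of $D_\epsilon$ are continuous in $(\gamma,G)$.

Finally, for smooth closed solutions the left-hand side of \eqref{weak} equals $\int_0^1\curl X(\gamma)\cdot S_x\,dx$, so \eqref{weak} holds. Both integrals in \eqref{weak} are invariant under shifts and continuous on $\mathcal C_{\mathrm{id}}$. The time-integrated identity therefore passes to the limit. This proves (d) and completes the proof of Theorem \ref{mainth}. \qed

\begin{remark}\label{sharp}\upshape
Neither of the two provisos in Theorem \ref{mainth} can be removed.

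The shifts are needed. The helix with $S=(a\cos\lambda x,a\sin\lambda x,\sqrt{1-a^2})$ and $\lambda\in2\pi\Z$ tends to a line as $a\to0$, but it slides along its axis with the arbitrary speed $a^2\lambda$. See \cite{JS2012} for closed examples.

Retracing must be excluded. Let $\gamma$ be the closed curve that runs along a segment of the $x_1$-axis and back, so that $M\equiv I$. Suppose that smooth closed approximations of $\gamma$ had solutions converging, uniformly on some $[0,T]$, to a path in $\mathcal C_{\mathrm{id}}$. Along this path $\tr M\equiv2$, and hence $M\equiv I$ by unitarity. By \eqref{treelike}, each curve on the path is tree-like, so $\oint x_1x_2\,dx_3=0$ at all times. But \eqref{weak} with $X=(0,0,x_1x_2)$ shows that this integral has derivative $-1$ at $t=0$.
\end{remark}

\begin{remark}\upshape
The theorem identifies the unique limit of smooth solutions. It does not assert uniqueness among all solutions of \eqref{weak}. The proof uses the unitarity of $\Phi$ for real $k$, and we make no claim for the defocusing equation.
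\end{remark}

\section{Example: Regular polygons}\label{polysec}
Let $\gamma_0\in\mathcal C_G$ be affine on $[0,1]$, with $\gamma_0(0)=0$ and with exterior angle $\theta\in(0,\pi)$ at its vertices. This includes the regular planar polygons and the helical ones, and it corresponds to a Dirac comb for \eqref{NLS}. For a polygon with consecutive unit tangents $S_j$, let $\varphi_j$ be the torsion angle, that is, the angle of the rotation about $S_j$ that takes the direction of $S_{j-1}\times S_j$ to that of $S_j\times S_{j+1}$.

\begin{theorem}\label{polyth}
Let $4\pi t=p/r$, where $p$ and $r$ are coprime positive integers. Then $\B_t\gamma_0$ is a polygon with sides of length $1/r$. Its exterior angles all have the same value $\theta_r$, and
\[
\cos\frac{\theta_r}{2}=\Big(\cos\frac\theta2\Big)^{1/r},\qquad \varphi_{j+p}=\varphi_j+\frac{2\pi}{r}\pmod{2\pi}.
\]
\end{theorem}

For a regular $K$-gon of length $2\pi$ at time $2\pi p'/(K^2q')$, with $p',q'$ coprime, rescaling gives $p/r=2p'/q'$. The polygon thus has $Kq'$ sides if $q'$ is odd and $Kq'/2$ sides if $q'$ is even, as predicted in \cite{HV2014}. As in that paper, the argument rests on Galilean symmetry. The new point is to show that this symmetry survives the limit, even though Theorem \ref{mainth} does not keep track of shifts.

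We first record that a polygon in $\mathcal C_G$ with exterior angles $\theta_j<\pi$ in one period satisfies
\begin{equation}\label{polyell}
\ell(k)=\im k+\sum_j\log\cos\frac{\theta_j}{2}+o(1),\qquad \im k\to+\infty .
\end{equation}
Indeed, a side of length $h$ contributes the factor $e^{-ikh}(P_j+o(1))$ to $M$, where $P_j=\frac12(I+\hat S_j)$. Unit vectors in the ranges of consecutive $P_j$ have an inner product of modulus $\cos(\theta_j/2)$.

\subsection{The Galilean symmetry}
For real $\varkappa$, define the curve $\Sigma_\varkappa\gamma$ by Sym's formula \cite{S1985}:
\[
\widehat{\Sigma_\varkappa\gamma}=i\,\Phi^{-1}\partial_k\Phi\big|_{k=\varkappa}.
\]
Its tangent is $\Phi(x,\varkappa)^{-1}\hat S\Phi(x,\varkappa)$, and its solution of \eqref{volterra} is $\Phi(x,\varkappa)^{-1}\Phi(x,k+\varkappa)$. It is screw-periodic with $g$ replaced by $M(\varkappa)^{-1}$, and its monodromy matrix is $M(k+\varkappa)$.

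Write $\cong$ for equality up to a proper rigid motion. The map $\Sigma_\varkappa$ is continuous, respects $\cong$, commutes with shifts up to $\cong$, and satisfies $\Sigma_\varkappa\Sigma_{\varkappa'}=\Sigma_{\varkappa+\varkappa'}$. On each side of $\gamma_0$, the matrix $\Phi(x,\pi)$ commutes with $\hat S$, and it equals $\pm I$ at the vertices. Hence $\Sigma_\pi\gamma_0=\gamma_0$.

For a smooth solution $\gamma$, let $\Phi(x,t,k)$ solve both equations \eqref{lax} with $\Phi(0,0,k)=I$, and use it in Sym's formula. A direct differentiation shows that
\begin{equation}\label{boost}
\tilde\gamma(x,t)=(\Sigma_\pi\gamma)(x+4\pi t,t)
\end{equation}
solves \eqref{BF}, and that $\Phi(\pi)^{-1}\Phi(k+\pi)$, evaluated at $(x+4\pi t,t)$, solves its Lax pair.

\begin{lemma}\label{galileo}
For every $t\ge0$, the curve $\gamma=\B_t\gamma_0$ satisfies $(\Sigma_\pi\gamma)(\cdot+4\pi t)\cong\gamma$.
\end{lemma}

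\begin{proof}
Put $A=1-\log\cos(\theta/2)$, let $\eta\ge2A$ be large, and put $k_1=i\eta$ and $k_2=\pi+i\eta$. In this proof, the constants depend only on $A$ and $t$. Let $\gamma_m$ be smooth solutions whose data tend to $\gamma_0$ uniformly in $\mathcal C_G$. By \eqref{polyell}, for large $m$ their defects satisfy $\delta(k_j)\le A/\eta$ for $j=1,2$.

Fix such an $m$. Let $\psi_j$ be Floquet solutions of \eqref{lax} for $\gamma_m$ at $k_j$, with $|\psi_j(0,0)|=1$ and offsets $c_j(t)$. Put
\[
b_j=\log|\psi_j|,\quad N_j=[\psi_j],\quad s_j=S\cdot N_j,\quad\rho_j=|S-N_j|,\quad\ell_j=\ell(k_j).
\]
We claim that
\begin{equation}\label{drift}
c_2(t)-c_1(t)=4\pi t+O(1/\eta).
\end{equation}
By \eqref{blinear}, the quantity
\[
\Lambda=\int_0^1\Big(\frac{b_2}{\ell_2}-\frac{b_1}{\ell_1}\Big)\frac{\partial_xb_1}{\ell_1}\,dx
\]
equals $c_1-c_2+O(1/\eta)$. As in Step 2 above, \eqref{rule} and integration by parts give
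\begin{align*}
\Lambda_t&=\frac1{\ell_1\ell_2}\int_0^1(\partial_tb_2\,\partial_xb_1-\partial_xb_2\,\partial_tb_1)\,dx\\
&=\frac{\eta^2}{\ell_1\ell_2}\int_0^1\big(S\cdot(N_1\times N_2)_x-4\pi s_1s_2\big)dx .
\end{align*}
To estimate the first term, let $Z=N_1-N_2$. By \eqref{rule},
\[
Z_x=-2\eta(s_1N_1-s_2N_2)-2\pi S\times N_2,\qquad |Z|_x\le-\eta(s_1+s_2)|Z|+2\pi\rho_2 .
\]
For $x'\le x$, the bound on the defects gives $\eta\int_{x'}^x(s_1+s_2)\ge\eta(x-x')-2A$. Hence
\[
|Z(x)|\le C\int_{-\infty}^xe^{-\eta(x-x')}\rho_2(x')\,dx',\qquad \eta\|Z\|_{L^2(0,1)}\le C\|\rho_2\|_{L^2(0,1)} .
\]
Since $N_1\times N_2=Z\times N_1$, we have $|S\cdot(N_1\times N_2)_x|\le C(\eta|Z|+\rho_2)\rho_1$. Also $\|\rho_j\|_{L^2(0,1)}^2\le2A/\eta$. Therefore $\Lambda_t=-4\pi+O(1/\eta)$, which proves \eqref{drift}.

Let $\tilde\gamma_m$ be obtained from $\gamma_m$ by \eqref{boost}. It has a Floquet solution at $k_1$ whose log-modulus is $b_2(x+4\pi t,t)$. By \eqref{blinear} and \eqref{drift}, the corresponding offset is
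\[
\tilde c(t)=c_2(t)-4\pi t+O(1/\eta)=c_1(t)+O(1/\eta).
\]
The data of $\tilde\gamma_m$ also tend to $\gamma_0$, locally uniformly, and their rigid motions tend to $G$. Apply Lemma \ref{keylemma} to both $\gamma_m$ and $\tilde\gamma_m$, with $k_0=k_1$ and $w=A/\eta$. For fixed $\epsilon$, the Darboux iterates and their offsets have the same limits for the two sequences. Letting $m\to\infty$ and then $\epsilon\to0$, we find for every $Y$ that
\[
\limsup_{m\to\infty}\ \sup_{|y|\le Y}\big|(\Sigma_\pi\gamma_m)(y+c_1(t)+4\pi t,t)-\gamma_m(y+c_1(t),t)\big|\le C/\eta .
\]
Now let $\eta\to\infty$, and take $m\to\infty$ along a diagonal sequence. By Theorem \ref{mainth}, a subsequence of the curves $\gamma_m(\cdot+c_1(t),t)$ converges, up to rigid motions, to a shift of $\B_t\gamma_0$. The lemma follows from the continuity of $\Sigma_\pi$.
\end{proof}

\subsection{The solution at rational times}
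We now prove Theorem \ref{polyth}. Let $4\pi t=p/r$ and $\gamma=\B_t\gamma_0$. Applying Lemma \ref{galileo} $r$ times and using periodicity, we get $\Sigma_{r\pi}\gamma\cong\gamma$. Thus there is a constant $U\in SU(2)$ such that $u(x)=\Phi(x,r\pi)U$ commutes with $\hat S(x)$ for almost every $x$.

Write $u=u_0I-i\hat v$, where $u_0^2+|v|^2=1$. Then $v$ is parallel to $S$, and $u_x=-ir\pi\hat Su$ gives $v_x=r\pi u_0S$. On the zero set of $v$ we have $v_x=0$ a.e., but also $|v_x|=r\pi$ a.e. Hence this set has measure zero.

On a component of $\{v\ne0\}$, the derivative $v_x$ is parallel to $v$. So $v/|v|$ is constant, and $\gamma$ moves along a line. A closed arc in a line is tree-like and $\gamma$ is reduced, so $S$ is constant on the component. There $u=\exp(-i(r\pi x+\mathrm{const})\hat S)$, which shows that the component has length exactly $1/r$. Consequently, $\gamma$ is a polygon whose vertices lie in a coset of $r^{-1}\Z$.

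The tangent of $\Sigma_\pi\gamma$ is obtained from $S$ by a rotation that depends continuously on $x$. Along each side, this rotation turns by $-2\pi/r$ about that side. Therefore $\Sigma_\pi$ preserves the exterior angles and decreases each torsion angle by $2\pi/r$. By Lemma \ref{galileo}, the exterior angles satisfy $\theta_{j+p}=\theta_j$. They also have period $r$, so they are all equal to some $\theta_r$, and $\theta_r<\pi$ because $\gamma$ is reduced.

Since $\ell$ is conserved, \eqref{polyell} gives $\cos^r(\theta_r/2)=\cos(\theta/2)$. In particular $\theta_r>0$, so the torsion angles are defined. Lemma \ref{galileo} then gives $\varphi_{j+p}-2\pi/r=\varphi_j$. \qed

\end{document}
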